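\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bL}{\bar{\Lambda}}
\newcommand{\eps}{\varepsilon}

\title[Flat bundles and finite generation]{Flat bundles over surfaces and finite generation of general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use $p$--adic deformations of flat bundles over a surface to study invertible matrices over the integral group ring of its fundamental group $\pi$. For a closed surface of negative Euler characteristic, $K_1(\Z\pi)$ is finitely generated, and every invertible matrix over $\Z\pi$ is stably a product of elementary and diagonal matrices. We prove that nevertheless $\GL_n(\Z\pi)$ is not finitely generated, for all $n$ in an infinite arithmetic progression. For the connected sum of three projective planes this happens for every $n\geq 3$. The theorem also applies to hyperbolic $3$--manifolds with positive first Betti number. Over all these integral group rings, injective stability for $K_1$ and normality of the elementary subgroup fail in arbitrarily large rank. We deduce that product cobordisms have arbitrarily large handle decompositions which cannot be cancelled without adding handles.
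\end{abstract}

\maketitle

\section{Introduction}

There are two ways to measure how far the invertible matrices over an integral group ring $\Z\Gamma$ are from being products of elementary ones. One may fix the size $n$ and compare $\GL_n(\Z\Gamma)$ with its elementary subgroup $\E_n(\Z\Gamma)$. Or one may let $n$ grow, which leads to the abelian group $K_1(\Z\Gamma)$ and to the Whitehead group $\mathrm{Wh}(\Gamma)$. For rings of finite stable rank, the theorems of Bass and Vaserstein~\cite{Bass,Vas} show that the two measurements agree once $n$ is large: $\E_n$ is normal in $\GL_n$, with quotient $K_1$. When $\Gamma$ is finitely generated and $n\geq 3$, the group $\E_n(\Z\Gamma)$ is finitely generated. So within a stable range, $\GL_n(\Z\Gamma)$ is finitely generated as soon as $K_1(\Z\Gamma)$ is.

Most group rings arising in geometry are not covered by this theory, even when their $K$--theory is completely understood. For example, if $\pi$ is the fundamental group of a closed aspherical surface, then $\mathrm{Wh}(\pi)=0$ by a theorem of Waldhausen~\cite{Wal}, and so $K_1(\Z\pi)=\{\pm1\}\times H_1(\pi)$. This leaves open whether $\GL_n(\Z\pi)$ is generated by elementary and diagonal matrices for large $n$, and even whether it is finitely generated. We answer both questions in the negative.

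Let $\Sigma$ be a closed connected surface with $\chi(\Sigma)<0$. We call an integer $n$ \emph{admissible} for $\Sigma$ if
$$n=2-m\chi(\Sigma)$$
for an integer $m\geq 2$; when $\Sigma$ is non-orientable we also allow $m=1$. Write $\GE_n$ for the subgroup of $\GL_n$ generated by the elementary and the diagonal matrices.

\medskip
\noindent{\bf Theorem \ref{main}}\quad
{\sl Let $\Gamma$ be a group which contains $\pi_1\Sigma$ and surjects onto $\Z$, and suppose that $\F_p\Gamma$ has no zero divisors for some prime $p$. If $n$ is admissible for $\Sigma$, then $\GL_n(\Z\Gamma)$ is not generated by $\GE_n(\Z\Gamma)$ and finitely many further matrices. In particular, it is not finitely generated.}
\medskip

The matrices we use become elementary after a single stabilization, so injective stability for $K_1$ fails at every admissible $n$. We also show that $\E_n(\Z\Gamma)$ is not normal in $\GL_n(\Z\Gamma)$. The hypotheses hold for surface groups themselves, and for many $3$--manifold groups.

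\begin{corollary}\label{examples}
The group $\GL_n(\Z\Gamma)$ is not finitely generated in the following cases.
\begin{enumerate}
\item $\Gamma=\pi_1(\mathbb{R}P^2\#\mathbb{R}P^2\#\mathbb{R}P^2)$ and $n$ is any integer $\geq 3$.
\item $\Gamma=\pi_1\Sigma$ and $n$ is admissible for $\Sigma$. For the orientable surface of genus two, this covers all even $n\geq 6$.
\item $\Gamma$ is the fundamental group of an orientable hyperbolic $3$--manifold of finite volume with $b_1>0$, such as a hyperbolic knot complement, and $n$ lies in a certain infinite arithmetic progression.
\end{enumerate}
\end{corollary}

I know of no earlier example of a finitely presented group for which $K_1(\Z\Gamma)$ is finitely generated while $\GL_n(\Z\Gamma)$ is infinitely generated for infinitely many $n$.

The known results for groups of this kind point in the opposite direction. Suslin~\cite{Sus} proved that $\GL_n(\Z\Gamma)=\GE_n(\Z\Gamma)$ for free abelian $\Gamma$ and all $n\geq3$. Cohn~\cite{Cohn} proved that $\GL_n(k\Gamma)=\GE_n(k\Gamma)$ for every $n$ when $\Gamma$ is free and $k$ is a field. The closest work to ours is that of Avramidi and Delzant~\cite{AD}, which extends Avramidi's division algorithm for surface groups~\cite{Av}. They show that $\GL_n(k\Gamma)=\GE_n(k\Gamma)$ whenever $\Gamma$ acts on a $\delta$--hyperbolic space with displacement greater than $100\,\delta\log_2((n+1)!)$. They deduce that $\GL_n(k\Gamma)$ is finitely generated if, in addition, $k$ is finite and $\Gamma$ is finitely generated. For a fixed surface group, their theorem covers finitely many $n$. Our matrices do not lie in $\GE_n(\Q\Gamma)$, so some restriction on $n$ in their first statement is necessary.

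On the negative side, Gerasimov~\cite{Ger} used free products of rings to obtain examples in which $\GE_n$ is a proper free factor of $\GL_n$. For the parallel problem in $K_0$, Nicholson~\cite{Nic} found a group whose integral group ring has non-free stably free modules of every positive rank; that group is not finitely generated. For matrices of size two, failure of finite generation is a classical phenomenon. It goes back to Nagao~\cite{Nag}, and is explained by actions on trees~\cite{Serre}. Bachmuth and Mochizuki~\cite{BM} treated Laurent polynomial rings by such methods.

The idea of the proof is that over a surface group, the free module of admissible rank $n$ sometimes behaves as though it had rank two. We start with a flat bundle on the punctured surface whose holonomy around the puncture differs from the identity by a matrix of rank one, divisible by $p$. Rank one perturbations of a defining relation are known to produce projective modules in the Calogero--Moser correspondence~\cite{BW,BCE}, and we borrow this device. It gives a splitting $(\Q\Gamma)^n=P\oplus \Q\Gamma$. Because surface groups have one end, $P$ looks one-dimensional to the $p$--adic valuation. We then consider $p$--adic norms on $(\Q\Gamma)^n$, in the spirit of Goldman and Iwahori~\cite{GI}, and find that the norms adapted to the splitting lie in a tree-like part of the space of all norms. Finally, integral matrices preserve the standard norm, so at first sight they are invisible to this geometry. We use the homomorphism $\Gamma\to\Z$ to move $\Z\Gamma$ to an unbounded subring of $\Q\Gamma$, where they become visible.

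Here is the plan of the paper. Section~\ref{prelim} introduces the valuation and the unbounded copy of $\Z\Gamma$. In Section~\ref{pairs} we pass from representations to splittings of free modules. Section~\ref{norms} uses norms to write $\GL_n(\Q\Gamma)$ as an increasing union of subgroups. The main theorem is proved in Section~\ref{proof}, and Section~\ref{handles} gives the application to handle decompositions. The appendix records the facts about Fox derivatives that we need.

\section{Elementary matrices and valuations}\label{prelim}

This section fixes our conventions and contains two simple lemmas. Modules are left modules, and elements of free modules are rows, on which matrices act from the right. Linear functionals are then given by columns.

\subsection{Stabilization}

Let $A$ be a ring. The \emph{elementary matrices} are the matrices $I+\lambda E_{ij}$, where $i\neq j$, $\lambda\in A$, and $E_{ij}$ is a matrix unit. They generate $\E_n(A)$. The following identity is standard.

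\begin{lemma}\label{stable}
Let $X$ be a column and $Y$ a row of length $n$ over $A$, with $YX=0$. Then $g=I+XY$ is invertible, and $\diag(g,1)\in \E_{n+1}(A)$.
\end{lemma}

\begin{proof}
The inverse of $g$ is $I-XY$, and
$$\begin{pmatrix} I&X\\0&1\end{pmatrix}\begin{pmatrix} g&0\\0&1\end{pmatrix}\begin{pmatrix} I&0\\-Y&1\end{pmatrix}
=\begin{pmatrix} I&X\\-Y&1\end{pmatrix}
=\begin{pmatrix} I&0\\-Y&1\end{pmatrix}\begin{pmatrix} I&X\\0&1\end{pmatrix}.$$
Each of the block unitriangular matrices here is a product of elementary matrices.
\end{proof}

\subsection{The $p$--adic valuation on a group algebra}

Until the end of Section~\ref{norms}, we fix a group $\Gamma$ and a prime $p$ such that $\F_p\Gamma$ has no zero divisors. We write
$$\Lambda=\Q\Gamma,\qquad R=\Z_{(p)}\Gamma,\qquad \bL=R/pR=\F_p\Gamma,$$
and denote reduction modulo $p$ by a bar. For $\lambda\in\Lambda$, let $\nu(\lambda)\in\Z\cup\{\infty\}$ be the least $p$--adic valuation of a coefficient of $\lambda$. Then $R=\{\nu\geq0\}$ and $\nu(\lambda+\mu)\geq\min(\nu(\lambda),\nu(\mu))$, with equality when $\nu(\lambda)\neq\nu(\mu)$. Since $\bL$ has no zero divisors, we also have
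$$\nu(\lambda\mu)=\nu(\lambda)+\nu(\mu).$$
For a row or column $z$, we let $\nu(z)$ be the least valuation of an entry.

\begin{definition}
A subring $\Lambda_0\subset\Lambda$ is \emph{large} if every element of $\Lambda$ has a non-zero integer multiple in $\Lambda_0$, and $\nu$ is not bounded below on $\Lambda_0$.
\end{definition}

The subring $\Z\Gamma$ is not large, since it lies in $R$. However, it may be carried to a large subring.

\begin{lemma}\label{twist}
If $\Gamma$ surjects onto $\Z$, then there is a ring automorphism $\alpha$ of $\Lambda$ such that $\alpha(\Z\Gamma)$ is large.
\end{lemma}

\begin{proof}
Given a surjection $\phi\colon\Gamma\to\Z$, set $\alpha(\gamma)=p^{\phi(\gamma)}\gamma$ for $\gamma\in\Gamma$ and extend linearly. The subring $\alpha(\Z\Gamma)$ spans $\Lambda$ over $\Q$, and $\nu(\alpha(\gamma))=\phi(\gamma)$.
\end{proof}

\section{Representations and exact pairs}\label{pairs}

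We now explain how representations of a punctured surface group give rise to splittings of free $\Lambda$--modules. The information we need is contained in one row and one column.

\begin{definition}\label{exact}
An \emph{exact pair} of length $n\geq3$ consists of a row $y$ and a column $x$, each with $n$ entries in $R$, such that $w=yx$ is a non-zero element of $p\Z_{(p)}$ and the following hold over $\bL$:
\begin{enumerate}
\item[(i)] every row $\bar z$ with $\bar z\bar x=0$ has the form $\bar\lambda\bar y$;
\item[(ii)] every column $\bar v$ with $\bar y\bar v=0$ has the form $\bar x\bar\mu$;
\item[(iii)] no column $\bar v$ satisfies $\bar y\bar v=1$.
\end{enumerate}
The \emph{depth} of the pair is the positive integer $\nu(w)$.
\end{definition}

Our goal is the following existence statement, which is the only place where surfaces enter the argument.

\begin{proposition}\label{existence}
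Suppose that $\Gamma$ contains $\pi_1\Sigma$ and that $n$ is admissible for $\Sigma$. Then there are exact pairs of length $n$ and arbitrarily large depth.
\end{proposition}

Both cases of the proof begin in the same way. Let $S=\langle s_1,\dots,s_l\mid r\rangle\subset\Gamma$ be the standard presentation of a closed aspherical surface group. The free group $F$ on the $s_i$ is the fundamental group of the punctured surface. Let $\rho\colon F\to\GL_m(\Z_{(p)})$ be a representation with $\rho(r)\equiv I \bmod p$. Define a ring homomorphism $\theta\colon\Z F\to M_m(R)$ by $\theta(s_i)=s_i\,\rho(s_i)$, where on the right $s_i$ is viewed in $\Gamma$. Form the block row and block column
$$Y=\bigl(\theta(\partial r/\partial s_1),\dots,\theta(\partial r/\partial s_l)\bigr),\qquad
X=\begin{pmatrix}\theta(s_1)-I\\ \vdots\\ \theta(s_l)-I\end{pmatrix}.$$
Fox's formula~\eqref{fox} gives
\begin{equation}\label{YX}
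YX=\rho(r)-I.
\end{equation}
By Proposition~\ref{cohomology} in the appendix, the matrices $\bar Y$ and $\bar X$ satisfy the block versions of (i)--(iii): every row killed by $\bar X$ is a combination of rows of $\bar Y$, every column killed by $\bar Y$ is a combination of columns of $\bar X$, and $\bar Y$ is not surjective on columns. If $m=1$ and $\rho(r)\neq 1$, we already have an exact pair.

\subsection{The non-orientable case}

Let $\Sigma$ be non-orientable, so that $\pi_1\Sigma=\langle s_1,\dots,s_l\mid s_1^2\cdots s_l^2\rangle$ with $l=2-\chi(\Sigma)\geq3$. Consider the homomorphism to $\Z/m$ sending $s_1$ to $1$, $s_2$ to $-1$ and the other generators to $0$. Its kernel contains the orientation-reversing element $s_3$. So the kernel is the group of a non-orientable surface with Euler characteristic $m\chi(\Sigma)$, whose standard presentation has $2-m\chi(\Sigma)$ generators. Replacing $\Sigma$ by this cover, we may assume that $n=l$.

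For $e\geq1$, take the rank one representation with $\rho(s_1)=1+p^e$ and $\rho(s_i)=1$ for $i>1$. Then $(Y,X)$ is an exact pair of length $n$, with $w=p^e(2+p^e)$. Its depth is at least $e$. This proves Proposition~\ref{existence} for non-orientable surfaces.

For example, when $l=3$ and $t=1+p^e$, the pair is
$$y=\bigl(1+ts_1,\;\; t^2s_1^2(1+s_2),\;\; t^2s_1^2s_2^2(1+s_3)\bigr),\qquad x=(ts_1-1,\;s_2-1,\;s_3-1)^{T}.$$

\subsection{The orientable case}

Now let $\Sigma$ be orientable of genus $h\geq2$, with relator $r=[a_1,b_1]\cdots[a_h,b_h]$, where $[a,b]=aba^{-1}b^{-1}$. Every rank one representation kills $r$, so we work in rank $m\geq2$ and then cancel the superfluous rows and columns. Let $C$ be the $m\times m$ permutation matrix with $C_{i,i+1}=1$ for $i<m$ and $C_{m,1}=1$. For $e\geq1$, put
$$\rho(a_1)=C,\qquad \rho(a_2)=\diag(-1,1,\dots,1),\qquad \rho(b_2)=I+p^eE_{1m},$$
and send the remaining generators to $I$. Then $\rho(r)=I+wE_{1m}$, where $w=-2p^e$.

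Let $y_0$ be the first row of $Y$, and let $Y'$ consist of its other $m-1$ rows. Let $x_0$ be the last column of $X$, and let $X'$ consist of its other $m-1$ columns. Equation~\eqref{YX} says that
$$Y'X=0,\qquad YX'=0,\qquad y_0x_0=w.$$

We next find invertible submatrices of $X'$ and $Y'$. The block of $X$ belonging to $a_1$ is $a_1C-I$. Let $J\subset\{1,\dots,2hm\}$ index the first $m-1$ rows of this block. The corresponding rows of $X'$ form a triangular matrix with $-1$ on the diagonal. Since $\partial r/\partial b_1=a_1-[a_1,b_1]$, the block of $Y$ belonging to $b_1$ is $a_1C-cI$, where $c=[a_1,b_1]\in\Gamma$. Let $J'$ index the last $m-1$ columns of this block. The corresponding columns of $Y'$ form a triangular matrix with $-c$ on the diagonal. Both submatrices are invertible over $R$, and $J\cap J'=\emptyset$.

Put $K=\{z\in R^{2hm}: zX'=0\}$. Then $R^{2hm}=K\oplus R^J$, and $K$ projects isomorphically onto the coordinates outside $J$. The rows of $Y'$ lie in $K$, and their $J'$--coordinates form an invertible matrix, so they extend to a basis of $K$. Hence $R^{2hm}$ has a basis in three parts: the $m-1$ rows of $Y'$, then
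$$n=2hm-2(m-1)=2-m\chi(\Sigma)$$
further elements of $K$, and finally the $m-1$ coordinate vectors indexed by $J$. In this basis
$$Y=\begin{pmatrix} *&y&0\\ I&0&0\end{pmatrix},\qquad X=\begin{pmatrix}0&0\\0&x\\U&*\end{pmatrix},$$
where $y$ is a row of length $n$, $x$ is a column of length $n$, and $U$ is invertible. In particular, $yx=y_0x_0=w$.

Row operations on $Y$ and column operations on $X$ remove the starred blocks and leave $y$ and $x$ unchanged. Thus, modulo $p$, the complex of free modules defined by $(\bar Y,\bar X)$ is the direct sum of the complex defined by $(\bar y,\bar x)$ and two contractible complexes. Conditions (i)--(iii) therefore pass from $(\bar Y,\bar X)$ to $(\bar y,\bar x)$. The pair $(y,x)$ is exact and has depth at least $e$, which finishes the proof of Proposition~\ref{existence}. \qed

\subsection{The splitting defined by an exact pair}

Let $(y,x)$ be an exact pair of length $n$ and depth $d$, and put
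$$P=\{u\in\Lambda^n: ux=0\}.$$
Since $w$ is a central unit of $\Lambda$, we have $\Lambda^n=P\oplus\Lambda y$. Explicitly, $z=u+\lambda y$ with $\lambda=w^{-1}zx$.

Note that $\bar x\neq0$. Otherwise (i) would make the first two coordinate rows both multiples of $\bar y$, which is impossible in a ring without zero divisors. In the same way, (ii) gives $\bar y\neq0$. So $\nu(x)=\nu(y)=0$. Also $P\neq0$, because $P=0$ would give $xy=wI$, and hence $\bar x\bar y=0$.

\begin{lemma}\label{lift}
Let $0\leq j\leq d$. If $z$ is a row over $R$ with $zx\in p^jR$, then $z=\lambda y+p^jz'$ with $\lambda$ and $z'$ over $R$. If $v$ is a column over $R$ with $yv\in p^jR$, then $v=x\mu+p^jv'$ with $\mu$ and $v'$ over $R$.
\end{lemma}

\begin{proof}
We treat rows by induction on $j$, the case $j=0$ being trivial. For $j\geq1$, write $z=\lambda y+p^{j-1}z''$. Both $zx$ and $\lambda w$ lie in $p^jR$, so $z''x\in pR$. By (i), $z''$ is a multiple of $y$ modulo $p$, which gives the claim. The argument for columns is the same, using (ii).
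\end{proof}

The next lemma is the precise sense in which $P$ looks one-dimensional.

\begin{lemma}\label{rankone}
For every column $v$ over $\Lambda$ there is a constant $A(v)\in\Z\cup\{\infty\}$ such that
$$\nu(uv)=\nu(u)+A(v)\qquad\text{for all }u\in P.$$
\end{lemma}

\begin{proof}
Replacing $v$ by $v-w^{-1}x(yv)$ does not change $uv$, so we may assume that $yv=0$. If $v=0$, take $A(v)=\infty$. Otherwise we show that $A(v)=\nu(v)+d$ works. After multiplying by powers of $p$, we may assume that $\nu(u)=\nu(v)=0$.

By Lemma~\ref{lift} we can write $u=\lambda y+wz$ over $R$, and $\bar\lambda\neq0$ because $\bar u\neq0$. The equation $ux=0$ gives $zx=-\lambda$. By (ii), $\bar v=\bar x\bar\mu$ with $\bar\mu\neq0$. Now $uv=w\,zv$, and
$$\bar z\bar v=\bar z\bar x\bar\mu=-\bar\lambda\bar\mu\neq0.$$
Hence $\nu(uv)=d$.
\end{proof}

We will also need to recover the depth from the $R$--module $\mathcal P=P\cap R^n$.

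\begin{lemma}\label{depth}
Let $j\geq 0$. If multiplication by $p^j$ on $\mathcal P$ factors through a free $R$--module, then $j\geq d$.
\end{lemma}

\begin{proof}
Define $q\colon R^n\to\mathcal P$ by $q(z)=wz-(zx)y$. Each $u\in\mathcal P$ has the form $\lambda y+wz$ with $zx=-\lambda$, as above, so $q$ is onto. If $q(z)=0$, then $\nu(zx)=\nu(wz)\geq d$, and so $z=w^{-1}(zx)y\in Ry$. Since $q(y)=0$, the kernel of $q$ is $Ry$, which is free of rank one.

The hypothesis provides an $R$--linear map $s\colon\mathcal P\to R^n$ with $qs=p^j$. The map $z\mapsto p^jz-sq(z)$ takes values in $Ry$, so it has the form $z\mapsto(zv)y$ for a column $v$ over $R$. Taking $z=y$ gives $yv=p^j$.

Suppose that $j<d$. By Lemma~\ref{lift}, $v=x\mu+p^jv'$, and therefore $1=p^{-j}w\mu+yv'$. Reducing modulo $p$ gives $\bar y\bar v'=1$, contrary to (iii).
\end{proof}

\section{Norms and thin steps}\label{norms}

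Fix $n\geq3$, and let $G=\GL_n(\Lambda)$. We will use the action of $G$ on norms to establish the following result.

\begin{proposition}\label{chain}
The group $G$ is the union of an increasing sequence of subgroups $G_0\subset G_1\subset\cdots$ with the following properties.
\begin{enumerate}
\item[(a)] $\GE_n(\Lambda)\subset G_0$.
\item[(b)] Let $(y,x)$ be an exact pair of length $n$ and depth greater than $D$. Then $I+xu\notin G_D$ for all $u\in P$ with $\nu(u)$ sufficiently negative.
\end{enumerate}
\end{proposition}

\subsection{A crossed homomorphism}

\begin{definition}
A \emph{norm} is a function $\omega\colon\Lambda^n\to\Z\cup\{\infty\}$ of the form
$$\omega(z)=\min_{v\in T}\nu(zv),$$
where $T$ is a finite set of columns over $\Lambda$, such that $\omega\leq\nu+C$ for some constant $C$.
\end{definition}

Every norm is automatically at least $\nu-C'$ for some constant $C'$. So any two norms differ by a bounded amount on non-zero vectors. The function $\nu$ is a norm, and if $\omega$ and $\omega'$ are norms, then so are $\min(\omega,\omega')$ and the \emph{shifts} $\omega+j$ for $j\in\Z$. We order norms pointwise.

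The group $G$ acts on norms from the left, by $(g\omega)(z)=\omega(zg)$. This action preserves the order, and the scalar matrix $p^jI$ acts as the shift by $j$. To each norm we attach the $R$--module $L_\omega=\{z:\omega(z)\geq0\}$.

\begin{definition}
A \emph{step} is a pair of norms $(\omega,\omega')$ with $\omega\leq\omega'\leq\omega+1$. The step is \emph{thin} if the three norms $\omega$, $\omega'$, $\omega+1$ are distinct, no norm lies strictly between $\omega$ and $\omega'$, and no norm lies strictly between $\omega'$ and $\omega+1$.
\end{definition}

A \emph{letter} is a thin step considered up to simultaneous shift; we write it as $[\omega,\omega']$. A step $(\omega,\omega')$ is thin if and only if $(\omega',\omega+1)$ is thin, and we set
$$[\omega,\omega']^{-1}=[\omega',\omega+1].$$
This is an involution on the set of letters. It has no fixed points, because $\omega'$ is not a shift of $\omega$. Let $\Phi$ be the free group whose elements are the reduced words in the letters, with this notion of inverse. The group $G$ permutes the letters, and so acts on $\Phi$.

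For a step $(\omega,\omega')$, let $\kappa(\omega,\omega')\in\Phi$ be $[\omega,\omega']$ if the step is thin, and $1$ otherwise.

\begin{lemma}\label{triangle}
If $\omega\leq\omega'\leq\omega''\leq\omega+1$, then $\kappa(\omega,\omega')\kappa(\omega',\omega'')=\kappa(\omega,\omega'')$.
\end{lemma}

\begin{proof}
This is clear if $\omega=\omega'$ or $\omega'=\omega''$. If $\omega''=\omega+1$, both sides equal $1$, by the definition of the inverse letter. In the remaining case all three inequalities are strict, and we claim that none of the three steps is thin. Indeed, $\omega''$ lies strictly between $\omega'$ and $\omega+1$, the norm $\omega+1$ lies strictly between $\omega''$ and $\omega'+1$, and $\omega'$ lies strictly between $\omega$ and $\omega''$.
\end{proof}

The next proof adapts the usual contraction of an affine building, in which every lattice is intersected with the multiples of a fixed one; compare~\cite{Gra}.

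\begin{lemma}\label{extend}
The function $\kappa$ extends uniquely to all pairs of norms in such a way that $\kappa(\omega,\omega')\kappa(\omega',\omega'')=\kappa(\omega,\omega'')$ always holds. The extension satisfies $\kappa(g\omega,g\omega')=g\cdot\kappa(\omega,\omega')$ for all $g\in G$.
\end{lemma}

\begin{proof}
Consider the graph whose vertices are the norms and whose directed edges are the steps. To an edge path we assign the product of the values of $\kappa$ along it, taking inverses for edges traversed backwards. It suffices to show that the graph is connected and that closed paths have product $1$. Equivariance then follows from uniqueness.

Fix a norm $\beta$. For any norm $\omega$ and any $j\in\Z$, put $\omega^j=\min(\omega,\beta+j)$. Then $\omega^j=\omega$ for $j\gg0$, and $\omega^j=\beta+j$ for $j\ll0$. The pairs $(\omega^j,\omega^{j+1})$ and $(\beta+j,\beta+j+1)$ are steps, so the graph is connected.

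Let $(\omega,\eta)$ be a step. For every $j$ we have
$$\omega^j\leq\eta^j\leq\eta^{j+1}\leq\omega^j+1\qquad\text{and}\qquad \omega^j\leq\omega^{j+1}\leq\eta^{j+1}\leq\omega^j+1.$$
So $(\omega^j,\eta^j)$ is a step, and two applications of Lemma~\ref{triangle} give
$$\kappa(\omega^j,\eta^j)\,\kappa(\eta^j,\eta^{j+1})=\kappa(\omega^j,\omega^{j+1})\,\kappa(\omega^{j+1},\eta^{j+1}).$$
Now take a closed path and replace each vertex $\omega$ by $\omega^j$. The last equation shows that the products for $j$ and for $j+1$ are conjugate in $\Phi$. For $j\gg0$ we have the original path, and for $j\ll0$ we have a constant path, whose product is $1$.
\end{proof}

Define $c\colon G\to\Phi$ by $c(g)=\kappa(\nu,g\nu)$. By Lemma~\ref{extend}, $c$ is a crossed homomorphism:
\begin{equation}\label{crossed}
c(gh)=c(g)\,\bigl(g\cdot c(h)\bigr).
\end{equation}
It follows that the preimage under $c$ of any $G$--invariant subgroup of $\Phi$ is a subgroup of $G$. For any norm $\omega$ we also have
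\begin{equation}\label{basepoint}
c(g)=\kappa(\nu,\omega)\,\kappa(\omega,g\omega)\,\bigl(g\cdot\kappa(\nu,\omega)\bigr)^{-1}.
\end{equation}

\begin{lemma}\label{GE}
We have $c(g)=1$ for all $g\in\GE_n(\Lambda)$.
\end{lemma}

\begin{proof}
Call a norm \emph{diagonal} if it has the form $\beta(z)=\min_i(\nu(z_i)+t_i)$ with $t_i\in\Z$. Raising one $t_i$ by $1$ gives a step $(\beta,\beta')$. This step is not thin: since $n\geq3$, raising a second $t_i$ produces a norm strictly between $\beta'$ and $\beta+1$. Hence $\kappa(\nu,\beta)=1$ for every diagonal norm $\beta$.

If $g$ is a diagonal matrix, then $g\nu$ is a diagonal norm, so $c(g)=1$. If $g=I+\lambda E_{ij}$, then $g$ fixes each diagonal norm with $\nu(\lambda)+t_j\geq t_i$, and \eqref{basepoint} gives $c(g)=1$. The lemma now follows from \eqref{crossed}.
\end{proof}

To define the subgroups $G_D$, we measure the distance from a norm to the orbit of $\nu$. Let $\delta(\omega)$ be the least $j\geq0$ such that
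$$g\nu\leq\omega\leq g\nu+j\qquad\text{for some }g\in G.$$
This number is finite, and it is invariant under $G$ and under shifts. The \emph{height} of a letter $[\omega,\omega']$ is $\max(\delta(\omega),\delta(\omega'))$. Heights are preserved by $G$ and by inversion. So the letters of height at most $D$ generate a $G$--invariant subgroup $\Phi_D\subset\Phi$, and we put
$$G_D=c^{-1}(\Phi_D).$$
These subgroups increase with $D$, and their union is $G$. Lemma~\ref{GE} gives part (a) of Proposition~\ref{chain}.

\subsection{Split norms}

We now show that exact pairs produce thin steps of large height. Let $(y,x)$ be an exact pair of length $n$ and depth $d$. For $a,b\in\Z$, define
$$\omega_{a,b}(u+\lambda y)=\min\bigl(\nu(u)+a,\ \nu(\lambda)+b\bigr)\qquad(u\in P,\ \lambda\in\Lambda).$$
The entries of $u$ and the coefficient $\lambda$ are linear functionals of $z=u+\lambda y$, and $\nu(z)\geq\min(\nu(u),\nu(\lambda))$. So $\omega_{a,b}$ is a norm. Evaluating on $P$ and on $y$ shows that these norms are all different.

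\begin{lemma}\label{thin}
Each step $(\omega_{a,b},\omega_{a,b+1})$ is thin, and has height at least $d$.
\end{lemma}

\begin{proof}
For a column $v$, let $A(v)$ be as in Lemma~\ref{rankone}, and let $B(v)=\nu(yv)$. For $z=u+\lambda y$ we have
\begin{equation}\label{AB}
\nu(zv)\geq\min\bigl(\nu(u)+A(v),\ \nu(\lambda)+B(v)\bigr),
\end{equation}
with equality whenever the two terms on the right differ. Testing on $P$ and on $y$, we see that a norm $\omega$ defined by a set $T$ satisfies $\omega\geq\omega_{a,b}$ if and only if $A(v)\geq a$ and $B(v)\geq b$ for all $v\in T$.

Suppose that $\omega_{a,b}\leq\omega\leq\omega_{a+1,b}$ and $\omega\neq\omega_{a+1,b}$. Then some $v\in T$ has $A(v)=a$ and $B(v)\geq b$. Let $z=u+\lambda y$. If $\nu(u)+a<\nu(\lambda)+b$, then equality holds in \eqref{AB}, and so
$$\omega(z)\leq\nu(zv)=\nu(u)+a=\omega_{a,b}(z).$$
Otherwise $\omega(z)\leq\omega_{a+1,b}(z)=\nu(\lambda)+b=\omega_{a,b}(z)$. Therefore $\omega=\omega_{a,b}$.

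Thus, for all $a$ and $b$, no norm lies strictly between $\omega_{a,b}$ and $\omega_{a+1,b}$. Exchanging the roles of the two summands, we find that no norm lies strictly between $\omega_{a,b}$ and $\omega_{a,b+1}$. Since $\omega_{a,b}+1=\omega_{a+1,b+1}$, the step is thin.

For the height, let $\omega=\omega_{a,b}$ and suppose that $g\nu\leq\omega\leq g\nu+j$. Then
$$p^jL_\omega\subset L_{g\nu}\subset L_\omega.$$
The module $L_{g\nu}=R^ng^{-1}$ is free, so multiplication by $p^j$ on $L_\omega$ factors through a free module. The same is then true for the direct summand $p^{-a}\mathcal P\cong\mathcal P$ of $L_\omega=p^{-a}\mathcal P\oplus p^{-b}Ry$. By Lemma~\ref{depth}, $j\geq d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{chain}(b)]
Write $\omega_j=\omega_{0,j}$ and $\eps_j=[\omega_j,\omega_{j+1}]$. Let $u\in P$ be non-zero, let $g=I+xu$, and put $s=\nu(wu)$. We may assume that $s<0$. For $u_0\in P$ we have
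$$(u_0+\lambda y)g^{\pm1}=(u_0\pm\lambda wu)+\lambda y.$$
Since $\nu(\lambda wu)=\nu(\lambda)+s$, both $g$ and $g^{-1}$ send $\omega_s$ to a norm which is at least $\omega_s$. Hence $g\omega_s=\omega_s$.

On the other hand, $g\omega_{s+1}$ and $\omega_{s+1}$ agree on $P$, while their values at $y$ are $s$ and $s+1$. So one is not a shift of the other, and therefore
\begin{equation}\label{moved}
g\cdot\eps_s\neq\eps_s.
\end{equation}

Let $W=\kappa(\omega_s,\omega_0)=\eps_s\eps_{s+1}\cdots\eps_{-1}$. This word is reduced, because $\eps_j^{-1}=[\omega_{j+1},\omega_j+1]$ and $\omega_j+1\neq\omega_{j+2}$. As $g$ fixes $\omega_s$, we have
$$\kappa(\omega_0,g\omega_0)=W^{-1}\,(g\cdot W).$$
By \eqref{moved}, this is a reduced word of length $2|s|$. By Lemma~\ref{thin}, all its letters have height at least $d$.

Now let $k=\kappa(\nu,\omega_0)$, a word which does not depend on $u$. Equation~\eqref{basepoint} gives
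$$c(g)=k\,W^{-1}(g\cdot W)\,(g\cdot k)^{-1}.$$
If $|s|$ exceeds the length of $k$, then some letter of $W^{-1}(g\cdot W)$ survives in the reduced form of $c(g)$. Since $d>D$, we conclude that $c(g)\notin\Phi_D$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

It remains to find matrices of the form $I+xu$ with integral entries. We prove the theorem in the following more precise form.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed connected surface with $\chi(\Sigma)<0$, and let $n$ be admissible for $\Sigma$. Let $\Gamma$ be a group which contains $\pi_1\Sigma$ and surjects onto $\Z$, and suppose that $\F_p\Gamma$ has no zero divisors for some prime $p$.
\begin{enumerate}
\item For every finite set $\mathcal F\subset\GL_n(\Q\Gamma)$, there is a matrix $g\in\GL_n(\Z\Gamma)$ with $\diag(g,1)\in\E_{n+1}(\Z\Gamma)$ which does not lie in the subgroup generated by $\mathcal F$ and $\GE_n(\Q\Gamma)$.
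\item The subgroup $\E_n(\Z\Gamma)$ is not normal in $\GL_n(\Z\Gamma)$.
\end{enumerate}
In particular, $\GL_n(\Z\Gamma)$ is not finitely generated, and the stabilization map
$$\GL_n(\Z\Gamma)/\E_n(\Z\Gamma)\longrightarrow\GL_{n+1}(\Z\Gamma)/\E_{n+1}(\Z\Gamma)$$
is not injective.
\end{theorem}

\begin{proof}
The automorphism $\alpha$ of Lemma~\ref{twist} induces an automorphism of $G=\GL_n(\Lambda)$ which preserves $\GE_n(\Lambda)$. So it is enough to prove (1) and (2) with $\Z\Gamma$ replaced by an arbitrary large subring $\Lambda_0\subset\Lambda$.

\smallskip
\noindent{\bf I. Infinite generation.} By Proposition~\ref{chain}, there is a $D$ such that $G_D$ contains both $\mathcal F$ and $\GE_n(\Lambda)$. By Proposition~\ref{existence}, there is an exact pair $(y,x)$ of length $n$ and depth greater than $D$. Choose a non-zero $u_1\in P$, and a non-zero integer $N$ such that $Nx$ and $Nu_1$ have entries in $\Lambda_0$. For $\tau\in\Lambda_0$, put
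$$g=I+(Nx)(\tau Nu_1).$$
Since $(\tau Nu_1)(Nx)=0$, Lemma~\ref{stable} shows that $g\in\GL_n(\Lambda_0)$ and $\diag(g,1)\in\E_{n+1}(\Lambda_0)$. We also have $g=I+xu$, where $u=N^2\tau u_1\in P$ and
$$\nu(u)=2\nu(N)+\nu(\tau)+\nu(u_1).$$
As $\Lambda_0$ is large, we can make $\nu(u)$ as negative as we like. Proposition~\ref{chain}(b) then gives $g\notin G_D$, which proves (1).

\smallskip
\noindent{\bf II. Non-normality.} Take $g$ as above, so that $c(g)\neq1$, and suppose that $\E_n(\Lambda_0)$ is normal in $\GL_n(\Lambda_0)$. Let $h\in\E_n(\Lambda_0)$, and write $hg=gh'$ with $h'\in\E_n(\Lambda_0)$. By \eqref{crossed} and Lemma~\ref{GE},
$$h\cdot c(g)=c(hg)=c(gh')=c(g).$$
So $h$ fixes the first letter $[\omega,\omega']$ of the reduced word $c(g)$. In particular, $h\omega$ is a shift of $\omega$.

Apply this to $h=I+\tau E_{12}$ with $\tau\in\Lambda_0$, and let $e_1,e_2$ be the first two coordinate rows. Since $e_2h=e_2$, the shift is zero. Thus $\omega(e_1+\tau e_2)=\omega(e_1)$ for every $\tau\in\Lambda_0$. But the left side tends to $-\infty$ with $\nu(\tau)$, a contradiction.
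\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
The group $\pi_1\Sigma$ surjects onto $\Z$. The kernel of such a surjection is the fundamental group of an open surface, and so is free. Hence $\pi_1\Sigma$ is locally indicable, and $\F_p[\pi_1\Sigma]$ has no zero divisors by Higman's theorem~\cite{Hig}. This proves (2). Part (1) is the case $\chi(\Sigma)=-1$.

For (3), we use two results about $3$--manifolds. First, the group algebra of a torsion-free $3$--manifold group over any field has no zero divisors, by Fisher and S\'anchez-Peralta~\cite{FS}. Second, the fundamental group of an orientable hyperbolic $3$--manifold of finite volume contains the group of a closed surface of genus at least two. This is due to Kahn and Markovic~\cite{KM} in the closed case, and to Cooper, Long and Reid~\cite{CLR} in the cusped case. The assumption $b_1>0$ provides the surjection onto $\Z$.
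\end{proof}

\begin{remark}
The surjection onto $\Z$ was used only to produce a large subring. Without it, the proof still applies to the large subring $\Z[1/p]\Gamma$. For instance, if $\Gamma$ is the fundamental group of any closed hyperbolic $3$--manifold, then $\GL_n(\Z[1/p]\Gamma)$ is infinitely generated for infinitely many $n$. I do not know whether this holds over $\Z$ when $b_1=0$.
\end{remark}

\begin{remark}
Our method says nothing about ranks that are not admissible. It would be interesting to know whether $\GL_n(\Z\pi)$ is finitely generated when $\pi$ is the orientable surface group of genus two and $n$ is odd. The method also needs a non-trivial valuation on the coefficients, so it does not decide whether the finite generation theorem of~\cite{AD} over finite fields holds for all $n$.
\end{remark}

\section{Handle decompositions of products}\label{handles}

The $s$--cobordism theorem is proved by introducing cancelling pairs of handles, and then sliding handles until they all cancel. When the relevant ring has a stable range, the algebraic part of this argument needs no new pairs once there are enough handles. Theorem~\ref{main} shows that for surface groups, no number of handles is enough.

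\begin{corollary}
Let $\Gamma$ and $n$ be as in Theorem~\ref{main}, and let $M$ be a closed connected smooth manifold of dimension at least five with fundamental group $\Gamma$. Then $M\times[0,1]$ has a handle decomposition relative to $M\times\{0\}$, with exactly $n$ handles of index two and $n$ handles of index three, which cannot be reduced to the empty decomposition by isotopies, handle slides and cancellations.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, there is a matrix $g\in\GL_n(\Z\Gamma)$ outside $\GE_n(\Z\Gamma)$ whose class in $K_1(\Z\Gamma)$ is zero. Milnor's construction~\cite[Section 11]{Mil} realizes any matrix in $\GL_n(\Z\Gamma)$ as the boundary matrix of an $h$--cobordism on $M$ with $n$ handles of index two and $n$ of index three. Apply it to $g$. The resulting $h$--cobordism has trivial Whitehead torsion, so it is a product by the $s$--cobordism theorem.

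Isotopies leave the boundary matrix unchanged. Handle slides, and changes in the ordering, orientations and base paths of the handles, multiply it on the left or right by elements of $\GE_n(\Z\Gamma)$. If a pair of handles cancels, then the corresponding entry is $\pm\gamma$ for some $\gamma\in\Gamma$. In that case row and column operations turn the matrix into $\diag(1,g')$, where $g'$ is the boundary matrix after cancellation. By induction on $n$, a decomposition which can be cancelled completely has its boundary matrix in $\GE_n(\Z\Gamma)$. This is not the case for $g$.
\end{proof}

\section{Appendix: Fox derivatives and twisted cohomology}

Here we verify the exactness statements used in Section~\ref{pairs}. They are standard consequences of the fact that the universal cover of an aspherical surface is a plane. Background on group cohomology can be found in~\cite{Brown}.

Let $F$ be free on $s_1,\dots,s_l$. The Fox derivatives $\partial r/\partial s_i\in\Z F$ of an element $r\in F$ satisfy
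\begin{equation}\label{fox}
\sum_{i=1}^l\frac{\partial r}{\partial s_i}\,(s_i-1)=r-1;
\end{equation}
see~\cite{Fox}. Let $S=\langle s_1,\dots,s_l\mid r\rangle$ be the standard presentation of a closed aspherical surface group. The cellular chain complex of the universal cover of the surface is a free resolution of $\Z$,
$$C_*\colon\qquad \Z S\longrightarrow(\Z S)^l\longrightarrow\Z S.$$
Its maps are right multiplication by the row $(\partial r/\partial s_i)$ and by the column $(s_i-1)$.

\begin{proposition}\label{cohomology}
Let $S\subset\Gamma$, and let $\rho$, $Y$ and $X$ be as in Section~\ref{pairs}. Then the complex of rows
$$\bL^m\xrightarrow{\ \cdot\bar Y\ }\bL^{lm}\xrightarrow{\ \cdot\bar X\ }\bL^m$$
and the complex of columns
$$\bL^m\xrightarrow{\ \bar X\cdot\ }\bL^{lm}\xrightarrow{\ \bar Y\cdot\ }\bL^m$$
are both exact in the middle. The last map in the complex of columns is not surjective.
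\end{proposition}

\begin{proof}
Since $\rho(r)\equiv I \bmod p$, the reduction $\bar\rho$ is a representation of $S$. So $\bar\theta(s)=s\,\bar\rho(s)$ defines a homomorphism $S\to\GL_m(\bL)$. Let $V$ be the space of rows of length $m$ over $\bL$, regarded as a right $S$--module through $\bar\theta$. Let $V'$ be the space of columns, regarded as a left $S$--module in the same way. The two complexes are $V\otimes_{\Z S}C_*$ and $\mathrm{Hom}_{\Z S}(C_*,V')$. They compute $H_*(S;V)$ and $H^*(S;V')$.

The module $V$ is free over $\F_pS$, with basis the rows $te_i$, where $t$ runs through representatives for $\Gamma/S$ and $1\leq i\leq m$. Indeed, for fixed $t$ and $s\in S$, the rows $te_i\,\bar\theta(s)=ts\,e_i\bar\rho(s)$ form an $\F_p$--basis of $ts\,\F_p^m$. Hence $H_1(S;V)=0$.

In the same way, $V'$ is a non-zero free $\F_pS$--module. Because $C_*$ is finitely generated, $H^*(S;V')$ is a non-empty direct sum of copies of
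$$H^*(S;\F_pS)\cong H^*_c(\mathbb{R}^2;\F_p).$$
This vanishes in degree one and equals $\F_p$ in degree two, which gives the two statements about columns.
\end{proof}

\end{document}
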